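\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}

\title{\bf On Bounded Motions of the Three-body Problem with Arbitrary Masses and Comparable Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By continuing a twist condition analytically from a hierarchical limit, we prove that for every choice of three positive masses the spatial three-body problem has a set of positive Lebesgue measure of quasi-periodic solutions whose mutual distances all stay between $1$ and $10$ for all time. This answers, for three bodies, Arnold's question of 1963 on bounded motions with arbitrary masses and comparable distances. The same argument gives a set of positive measure of quasi-periodic solutions for the true masses of the Sun, Jupiter and Saturn, with small eccentricities and with the ratio of the semi-major axes within one percent of the observed one. All of these solutions lie near a family of elliptic relative periodic orbits. The equations are not truncated, and the only numerical work is the evaluation of some elementary expressions at two points.

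\medskip
\noindent{\bf 2020 AMS Subject Classification} 70F07, 70F15, 70H08, 37J40, 70K45.
\end{abstract}

\section{Introduction}

Three particles with masses $m_1,m_2,m_3>0$ and positions $\mathbf q_1,\mathbf q_2,\mathbf q_3\in\mathbb R^3$ move under their mutual attraction according to
\begin{equation}\label{newton}
\ddot{\mathbf q}_k=\sum_{j\ne k}\frac{m_j(\mathbf q_j-\mathbf q_k)}{|\mathbf q_j-\mathbf q_k|^3},\qquad k=1,2,3.
\end{equation}
The center of mass is kept at rest at the origin, so the phase space has dimension $12$.

In 1963 Arnold \cite{A63} proved that the bounded motions of two sufficiently light planets in a plane fill a set of positive measure. He then asked whether bounded motions fill a set of positive measure in the three-body problem, and in the $N$-body problem, \emph{for any values of the masses and for distances comparable with each other} (\cite{AP}, Problem 1963-3).

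The general existence theorems concern two perturbative regimes, and each of them gives up one of these two requirements.

In the planetary regime the distances are comparable, but one mass must dominate by a sufficiently large factor. Arnold's theorem was extended to the spatial three-body problem by Robutel \cite{Rob}, and to any number of planets by Herman and F\'ejoz \cite{F04} and by Chierchia and Pinzari \cite{CP}.

In the lunar regime the masses are arbitrary, but one body must be sufficiently far from the other two; see Jefferys and Moser \cite{JM}, F\'ejoz \cite{F02} and Zhao \cite{Zhao}. The required separation is not explicit in these works.

When the smallness conditions of KAM theory are made explicit, they are very severe. H\'enon \cite{Hen} found a threshold of order $10^{-333}$ for the restricted problem. With computer assistance, Castan \cite{Cas} reached mass ratios of about $10^{-85}$ in the planar planetary problem, whereas Jupiter has about $10^{-3}$ solar masses. Realistic parameters have been treated for restricted or truncated models by Celletti and Chierchia \cite{CC} and by Locatelli and Giorgilli \cite{LG}. Figueras and Haro \cite{FH} computed a torus of the planar Sun--Jupiter--Saturn problem with realistic eccentricities, checked the hypotheses of a KAM theorem numerically, and announced a rigorous validation. Tori with comparable distances are also known in the planar problem near two special solutions: the Lagrange triangle when one mass dominates \cite{Yu19}, and the figure eight for equal masses, by a computer-assisted proof of Kapela and Sim\'o \cite{KS}.

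Our starting point is an idea from the work of Yu \cite{Yu} on periodic orbits near the Euler--Moulton relative equilibria. The Birkhoff invariants of those equilibria are algebraic functions of the masses. Yu therefore verifies nonresonance and twist only in a hierarchical limit, where they can be computed, and obtains them for almost all masses, however far from that limit. Analyticity in the semi-major axes had been used in a similar way for the secular system of light planets \cite{Rob,F04}.

We apply this idea to a family of relative periodic orbits, with the masses fixed and the ratio $\alpha$ of two orbital radii as the parameter. The family consists of the nearly circular, coplanar, prograde orbits which go back to Hill \cite{Hill} and Poincar\'e \cite{Poi}; see also Hadjidemetriou \cite{Had}. The KAM theorem at an elliptic periodic orbit has no smallness hypothesis, and nonresonance and twist need only be checked as $\alpha\to0$. Explicit estimates are thus needed only for the existence and the linear stability of one periodic orbit. We prove existence by majorants, as was done for Hill's problem by Lyapunov and Wintner (see \cite{Win}), and linear stability by Krein's definiteness argument. Both estimates are uniform in the masses and reach far beyond the range of quantitative KAM theory quoted above.

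Our first result (Theorem \ref{main1}) is that for all positive masses there is a set of positive measure of quasi-periodic solutions of (\ref{newton}) with
\[
1<|\mathbf q_j(t)-\mathbf q_k(t)|<10\qquad\text{for all }t\in\mathbb R,\ j\ne k .
\]
This settles the three-body case of Arnold's question, with a constant that does not depend on the masses. Our second result (Theorem \ref{main2}) gives a set of positive measure of quasi-periodic planetary motions whenever
\[
m_2\le 10^{-3}m_1,\qquad m_3\le 3\cdot10^{-4}m_1,
\]
with the ratio of the semi-major axes within one percent of any prescribed number in $(0,0.44]\cup[0.53,0.55]$. The masses of Jupiter and Saturn, about $0.955\cdot10^{-3}$ and $0.286\cdot10^{-3}$ solar masses, and the ratio of their semi-major axes, about $0.545$, lie in this range.

We do not treat $N\ge4$, and the method gives no lower bound for the measure. The eccentricities in Theorem \ref{main2} are smaller than those of Jupiter and Saturn, so nothing is claimed about the actual orbits of these planets.

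The rest of the paper has five sections. \textbf{Section 2} collects the classical facts that we use and formulates the continuation principle. \textbf{Section 3} writes the planar equations in frames moving with the bodies, and \textbf{Section 4} gives the reduced Hamiltonian of the spatial problem. In \textbf{Section 5} we construct the periodic orbits and prove that they are elliptic. In \textbf{Section 6} we verify nonresonance and twist and deduce the two results.

\section{Classical Results on Symplectic Maps}

Let $P$ be a germ of an analytic symplectic map at a fixed point in dimension $2d$, with multipliers $\lambda_1^{\pm1},\dots,\lambda_d^{\pm1}$. The fixed point is \emph{elliptic} if all $|\lambda_j|=1$. It is \emph{nonresonant} if
\[
\lambda_1^{k_1}\cdots\lambda_d^{k_d}\ne1\qquad\text{for }k\in\mathbb Z^d,\quad 0<|k_1|+\dots+|k_d|\le4 .
\]
At a nonresonant fixed point, elliptic or not, there are complex symplectic coordinates $(u,v)$ in which $P$ has the Birkhoff normal form
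\[
u_j\mapsto\lambda_ju_j\Big(1+\sum_k\tau_{jk}u_kv_k\Big)+O_4,\qquad
v_j\mapsto\lambda_j^{-1}v_j\Big(1-\sum_k\tau_{jk}u_kv_k\Big)+O_4 .
\]
The symmetric matrix $\tau$ is unique up to a permutation of the indices and the substitutions $(u_j,v_j)\to(v_j,-u_j)$, which change the sign of one row and one column. Hence $\det\tau$ is an invariant of $P$.

\begin{definition}
A fixed point is \emph{nondegenerate} if it is nonresonant and $\det\tau\neq0$. A periodic orbit of a Hamiltonian system is called elliptic, or nondegenerate, if the fixed point of its Poincar\'e map on the energy level is.
\end{definition}

\begin{theorem}[KAM \cite{A63,AKN,Pos}]\label{kam}
In every neighbourhood of a nondegenerate elliptic fixed point of a real analytic symplectic map, a set of positive measure is filled by invariant $d$-dimensional tori on which the map is analytically conjugate to a Diophantine translation.
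\end{theorem}

The next lemma is the form in which we use the idea of \cite{Yu}. The fixed points in it need not be elliptic. This matters in the planetary case, where our family crosses the $3:1$ resonance.

\begin{lemma}\label{cont}
Let $P_\alpha$ be germs of real analytic symplectic maps at fixed points, with $\alpha$ in an open interval. Suppose that near each parameter value they depend analytically on $\alpha$ in suitable symplectic coordinates. If one $P_\alpha$ is nondegenerate, then all but countably many are.
\end{lemma}

\begin{proof}
Each local family extends holomorphically to a disc centered on the interval. Let $\mathcal U$ be the union of these discs. The product of the numbers $\lambda^k-1$ over $0<|k|\le4$ is a polynomial in the coefficients of the characteristic polynomial of $DP_\alpha$. It is therefore holomorphic on $\mathcal U$, and its zero set $\mathcal Z$ is discrete by hypothesis. Outside $\mathcal Z$ the multipliers are simple and all divisors in the normalization are nonzero. So $\det\tau$ is holomorphic on each disc minus $\mathcal Z$, and these functions agree on overlaps by the identity theorem. Since $\mathcal U\setminus\mathcal Z$ is connected and $\det\tau\not\equiv0$, its zeros are countable.
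\end{proof}

Existence of the periodic orbits will follow from a fixed point theorem for holomorphic maps.

\begin{theorem}[Earle--Hamilton \cite{EH}]\label{eh}
Let $\mathcal B$ be a bounded domain in a complex Banach space. A holomorphic map $\mathcal B\to\mathcal B$ whose image is at positive distance from the complement of $\mathcal B$ has a unique fixed point, and all its orbits converge to that point.
\end{theorem}

Their ellipticity will follow from a special case of Krein's theory (see \cite{YS}). We write $[\cdot,\cdot]$ for a symplectic form.

\begin{lemma}\label{krein}
Let $L_\varsigma$, $0\le\varsigma\le1$, be a continuous family of real linear maps preserving a continuous family of symplectic forms $[\cdot,\cdot]_\varsigma$. Suppose that no $L_\varsigma$ has the eigenvalue $1$ or $-1$, and that the quadratic form $[v,L_0v]_0$ is definite. Then all eigenvalues of $L_1$ have modulus one.
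\end{lemma}

\begin{proof}
The quadratic form $[v,L_\varsigma v]_\varsigma$ is $L_\varsigma$-invariant. Its polar form is $\frac12[u,(L_\varsigma-L_\varsigma^{-1})v]_\varsigma$, which is nonsingular for all $\varsigma$. Hence it stays definite.
\end{proof}

\section{Preliminaries}

Put $M_1=m_1+m_2$, $M_2=M_1+m_3$, $\sigma_j=m_j/M_1$ for $j=1,2$, and
\[
\mu_1=\frac{m_1m_2}{M_1},\qquad \mu_2=\frac{m_3M_1}{M_2},\qquad \kappa_1=\frac{m_3}{M_1},\qquad \kappa_2=\sigma_1\sigma_2 .
\]
Then $\mu_jM_j\kappa_j=\mu_1m_3$ for $j=1,2$. The Jacobi vectors are $x_1=\mathbf q_2-\mathbf q_1$ and $x_2=\mathbf q_3-\sigma_1\mathbf q_1-\sigma_2\mathbf q_2$. Let $r_j=|x_j|$, and let $\theta$ be the angle between them. For $r_1<r_2$ the energy is
\begin{equation}\label{energy}
H=\sum_{j=1}^2\mu_j\Big(\frac{|\dot x_j|^2}{2}-\frac{M_j}{r_j}\Big)-\mu_1m_3V,\qquad
V=\sum_{l\ge2}c_l\frac{r_1^l}{r_2^{l+1}}P_l(\cos\theta),
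\end{equation}
where $P_l$ is the Legendre polynomial and $c_l=\sigma_1^{l-1}-(-\sigma_2)^{l-1}$. In particular $c_2=1$ and $|c_l|\le1$. The equations of motion are
\begin{equation}\label{jac}
\ddot x_j=M_j\nabla_{x_j}\big(r_j^{-1}+\kappa_jV\big),\qquad j=1,2 .
\end{equation}
In this section and in Section 5 we use only $|c_l|\le1$. Everything there holds equally for the Hamiltonian system in which $V$ is replaced by $\varsigma V$, $0\le\varsigma\le1$.

\subsection{Moving Frames}

Consider motions in the horizontal plane $\mathbb C$, with $x_j=r_je^{\ii\theta_j}$, $\dot\theta_j>0$ and $\theta=\theta_1-\theta_2$. We describe the osculating ellipse of $x_j$ in the frame which turns with $x_j$, by the classical variables
\[
p_j=\frac{r_j^4\dot\theta_j^2}{M_j},\qquad Z_j=X_j+\ii Y_j=\frac{p_j}{r_j}-1+\ii\,\dot r_j\sqrt{\frac{p_j}{M_j}} .
\]
The ellipse has eccentricity $|Z_j|$ and semi-major axis $a_j=p_j/(1-|Z_j|^2)$. Its angular momentum is $G_j=\mu_j\sqrt{M_jp_j}$ and its Kepler energy is $-\mu_jM_j/(2a_j)$.

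Given $\alpha>0$, write
\[
p_1/p_2=\alpha e^w,\qquad \nu=\alpha^{3/2}\sqrt{1+\kappa_1}.
\]
Then
\begin{equation}\label{sN}
s:=\frac{r_1}{r_2}=\alpha e^w\frac{1+X_2}{1+X_1},\qquad
\mathcal N:=\frac{\dot\theta_2}{\dot\theta_1}=\nu e^{3w/2}\Big(\frac{1+X_2}{1+X_1}\Big)^2 .
\end{equation}

\subsection{Equations of Motion in the Moving Frames}

Set $A_j=\kappa_jr_j^2\,\partial V/\partial r_j$ and $B_j=\kappa_jr_j\,\partial V/\partial\theta_j$. The tangential and radial components of (\ref{jac}) give
\[
\frac{d\log p_j}{d\theta_j}=\frac{2B_j}{1+X_j},\qquad
\frac{dX_j}{d\theta_j}=-Y_j+2B_j,\qquad
\frac{dY_j}{d\theta_j}=X_j+A_j+\frac{B_jY_j}{1+X_j}.
\]
When $\mathcal N<1$ we may take $\theta$ as the independent variable, and a prime will denote $d/d\theta$. Put
\[
\rho=\frac{\mathcal N}{1-\mathcal N},\qquad \vartheta_1=\theta_1'=1+\rho,\qquad \vartheta_2=\theta_2'=\rho .
\]
The equations become
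\begin{equation}\label{sys}
Z_j'=\vartheta_j(\ii Z_j+\Phi_j),\qquad (\log p_j)'=\frac{2\vartheta_jB_j}{1+X_j},\qquad
\Phi_j=2B_j+\ii A_j+\frac{\ii B_jY_j}{1+X_j}.
\end{equation}
The right-hand sides depend only on $Z_1,Z_2,w$ and $\theta$.

\subsection{Majorants}

Recall that $P_l(\cos\theta)=\sum_k\chi_{l,k}e^{\ii k\theta}$. The sum is over $|k|\le l$ with $k\equiv l\pmod 2$, and
\[
\chi_{l,k}=4^{-l}\binom{l+k}{(l+k)/2}\binom{l-k}{(l-k)/2},\qquad \sum_k\chi_{l,k}=1,\qquad \sum_kk^2\chi_{l,k}=\frac{l(l+1)}2 .
\]
By (\ref{energy}),
\begin{equation}\label{fourier}
\begin{aligned}
2B_1+\ii A_1&=\ii\kappa_1\sum_{l\ge2}c_ls^{l+1}\sum_k(l+2k)\chi_{l,k}e^{\ii k\theta},\\
2B_2+\ii A_2&=-\ii\kappa_2\sum_{l\ge2}c_ls^{l}\sum_k(l+1+2k)\chi_{l,k}e^{\ii k\theta},
\end{aligned}
\end{equation}
where $2B_j$ is the contribution of the term $2k$. The Cauchy--Schwarz inequality gives
\[
\sum_k|l+2k|\chi_{l,k}\le\sqrt{3l^2+2l}\le\frac{7l+2}4,\qquad
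\sum_k|l+1+2k|\chi_{l,k}\le\sqrt{(l+1)(3l+1)}\le\frac{7l+5}4 ,
\]
and $\sum_k|2k|\chi_{l,k}$ obeys both bounds. Consequently $2B_j+\ii A_j$ and $2B_j$, as power series in $s$ whose coefficients are measured by the $\ell^1$ norm of their Fourier series, are both majorized by $F_j$, where
\begin{equation}\label{F}
F_1(s)=\kappa_1\frac{s^3(16-9s)}{4(1-s)^2},\qquad F_2(s)=\kappa_2\frac{s^2(19-12s)}{4(1-s)^2}.
\end{equation}

Four harmonics need separate bounds. Since
\[
\frac{\chi_{l+2,k}}{\chi_{l,k}}=\frac{(l+1)^2-k^2}{(l+2)^2-k^2}\le\frac{(l+1)^2}{(l+2)^2},
\]
the number $(l+c)\chi_{l,k}$ decreases under $l\to l+2$ for every $c\ge1$. So for $l\geq2$,
\begin{equation}\label{harm}
(l+2)\chi_{l,1}\le\tfrac{15}{16},\qquad (l+4)\chi_{l,2}\le\tfrac94,\qquad (l+1)\chi_{l,0}\le\tfrac34,\qquad (l+3)\chi_{l,1}\le\tfrac98 .
\end{equation}

\section{Hamiltonian Near Circular Motions}

In the spatial problem, fix the angular momentum to be vertical and of length $C>0$, and divide by the rotations about the vertical axis. These act freely, so the reduced space is an analytic symplectic manifold of dimension $8$. From now on, periodic orbits and their Poincar\'e maps refer to this space; the maps have dimension $6$.

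We recall Jacobi's elimination of the nodes in a form which is regular at prograde circular coplanar motions (compare \cite{Rob}). Let $e_j,i_j,\ell_j,\varpi_j,\Omega_j$ be the eccentricity, inclination, mean longitude, longitude of the pericenter and longitude of the node of the $j$-th ellipse. Put
\[
\Lambda_j=\mu_j\sqrt{M_ja_j},\qquad G_j=\Lambda_j\sqrt{1-e_j^2},\qquad I_j=\Lambda_j-G_j,\qquad \Upsilon_j=G_j(1-\cos i_j).
\]
Poincar\'e's variables $\Lambda_j$, $\ell_j$, $\sqrt{I_j}\,e^{-\ii\varpi_j}$, $\sqrt{\Upsilon_j}\,e^{-\ii\Omega_j}$ are analytic coordinates near such motions. The symplectic form is $\sum_j(d\Lambda_j\wedge d\ell_j-dI_j\wedge d\varpi_j-d\Upsilon_j\wedge d\Omega_j)$.

When the angular momentum is vertical, $\Omega_2=\Omega_1+\pi$. With $I_3=\Upsilon_1+\Upsilon_2=G_1+G_2-C$ we then have
\[
\Upsilon_1=I_3\,\frac{C+G_2-G_1}{2C},\qquad \Upsilon_2=I_3\,\frac{C+G_1-G_2}{2C}.
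\]
Thus both inclination variables are analytic nonzero multiples of $\sqrt{I_3}\,e^{-\ii\Omega_1}$. Set $\varpi_3=\Omega_1$ and
\[
\Lambda=\Lambda_1,\quad \ell=\ell_1-\ell_2,\quad \varphi_j=\ell_2-\varpi_j,\quad z_j=\sqrt{I_j}\,e^{\ii\varphi_j},\quad S=I_1+I_2+I_3=|z|^2 .
\]
Then $\Lambda_2=C-\Lambda+S$, and $(\Lambda,\ell,z)$ are analytic coordinates on the reduced space near $z=0$. The symplectic form is $d\Lambda\wedge d\ell+\sum_{j=1}^3 dI_j\wedge d\varphi_j$, and the Hamiltonian is
\begin{equation}\label{Hred}
H=-\frac{h_1}{2\Lambda^2}-\frac{h_2}{2(C-\Lambda+S)^2}-\mu_1m_3V,\qquad h_j=\mu_j^3M_j^2 .
\end{equation}
The mutual inclination $i$ is given by
\begin{equation}\label{incl}
1-\cos i=I_3\Big(\frac1{G_1}+\frac1{G_2}\Big)-\frac{I_3^2}{2G_1G_2}.
\end{equation}
Let $V_2$ be the term $l=2$ of $V$. Its average over $\ell_1$ and $\ell_2$ is the classical quadrupolar potential \cite{LZ,Zhao}:
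\begin{equation}\label{quad}
\langle V_2\rangle=\frac{a_1^2\,Q}{16a_2^3(1-e_2^2)^{3/2}},\qquad
Q=(2+3e_1^2)(2-3\sin^2i)+15e_1^2\sin^2i\,\cos2(\varphi_1-\varphi_3).
\end{equation}

\section{Elliptic Periodic Orbits of the Three-body Problem}

We treat two ranges of parameters at the same time. The orbits will exist for $0<\alpha\le\alpha^*$ and will be elliptic for $\alpha\in J$.

\medskip
\noindent\textbf{A. Arbitrary masses.} $\kappa_1\le\frac12$, $\kappa_2\le\frac14$, $\alpha^*=0.12$ and $J=(0,0.12]$. Any three masses satisfy these conditions when $m_3$ is the smallest of them.

\medskip
\noindent\textbf{B. Planetary masses.} $\kappa_1\le3\cdot10^{-4}$, $\kappa_2\le10^{-3}$, $\alpha^*=0.55$ and $J=(0,0.44]\cup[0.53,0.55]$.

\medskip
The \emph{corner} of a range is the point where $\kappa_1,\kappa_2,\alpha$ take their largest values. A star denotes a value at the corner.

\subsection{The Constants}

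Fix the following radii $R_0,R_1,R_2$ and factor $\xi$:
\[
\begin{array}{c|cccc}
 &R_0&R_1&R_2&\xi\\\hline
\text{A}&0.007&0.03&0.011&1.05\\
\text{B}&0.006&0.004&0.008&1.02
\end{array}
\]
In both cases $e^{R_0}(1+R_2)/(1-R_1)\le\xi$. Define
\[
\rho_0=\frac{\nu}{1-\nu},\qquad \bar\rho=\frac{\nu\xi^2}{1-\nu\xi^2},\qquad d=\min(\rho_0,1-\rho_0),\qquad g=\frac{\bar\rho-\rho_0}{d}.
\]
Let $\vartheta_j^0$ and $\bar\vartheta_j$ be the values of $\vartheta_j$ at $\rho=\rho_0$ and $\rho=\bar\rho$. For $j=1,2$ put
\[
\bar F_j=\frac{F_j(\alpha\xi)}{1-R_j},\qquad
\widetilde F_j=\frac{\alpha\xi}{1-R_j}\,\frac{dF_j}{ds}(\alpha\xi),\qquad
D_j=\frac{\bar\vartheta_j\bar F_j-\vartheta_j^0F_j(\alpha)}{d},
\]
and
\begin{align*}
E_1&=(1+\rho_0)\Big[F_1(\alpha)+\frac{\kappa_1\alpha^3}{1-\alpha^2}\Big(\frac{\alpha}{\rho_0}+\frac{9}{4(1-\rho_0)}\Big)\Big],\\
E_2&=\rho_0\Big[F_2(\alpha)+\frac{\kappa_2\alpha^2}{1-\alpha^2}\Big(\frac{3}{4\rho_0}+\frac{9\alpha}{8(1-\rho_0)}\Big)\Big],\\
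\beta_j&=1.14\,\big[\,2\bar\rho(1+\bar\rho)(R_j+\bar F_j)+\bar\vartheta_j(\widetilde F_j+\tfrac12\bar F_j)\big],\qquad
\beta=\bar\rho-\rho_0+\beta_1+\beta_2 .
\end{align*}
Finally, the strengths of the two perturbations are measured by
\[
\eta_1=\frac{\kappa_1\alpha^3}{\nu}=\frac{\kappa_1\alpha^{3/2}}{\sqrt{1+\kappa_1}},\qquad \eta_2=\kappa_2\alpha^2 .
\]
At the corners these quantities have the following values, to four significant digits.
\[
\begin{array}{c|ll|ll}
 &\multicolumn{2}{c|}{\text{A}}&\multicolumn{2}{c}{\text{B}}\\\hline
\nu,\ g&0.05091&0.1086&0.4080&0.1555\\
\rho_0,\ \bar\rho&0.05364&0.05947&0.6891&0.7374\\
\eta_1,\ \eta_2&0.01697&0.003600&0.0001223&0.0003025\\
F_1(\alpha),\ F_2(\alpha)&0.004162&0.02041&0.0006809&0.004631\\
\bar F_1,\ \bar F_2&0.005017&0.02297&0.0007555&0.005049\\
\widetilde F_1,\ \widetilde F_2&0.01611&0.05057&0.003849&0.02023\\
E_1,\ E_2&0.008647&0.003862&0.002121&0.004111\\
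D_1,\ D_2&0.01734&0.005055&0.0005225&0.001712\\\hline
E_j+D_j+gR_j,\ j=1,2&0.02925&0.01011&0.003266&0.007067\\
\bar\vartheta_1\bar F_1+\bar\vartheta_2\bar F_2,\ \ \beta/\rho_0&0.006681&0.7911&0.005036&0.1856
\end{array}
\]

\begin{lemma}\label{const}
Throughout each range, $g\le g^*<1$ and
\begin{equation}\label{ineq}
E_j+D_j<\frac{\eta_j}{\eta_j^*}(1-g^*)R_j,\qquad \bar F_j\le\frac{\eta_j}{\eta_j^*}\bar F_j^*,\qquad \bar\vartheta_1\bar F_1+\bar\vartheta_2\bar F_2<R_0 .
\end{equation}
If $\alpha\in J$, then also $\beta<\operatorname{dist}(\rho_0,\frac12\mathbb Z)$.
\end{lemma}

\begin{proof}
The four numbers $\alpha,\nu,\eta_1,\eta_2$ are largest at the corner. Regard them as independent variables by substituting $\kappa_1\alpha^3=\eta_1\nu$ and $\kappa_2\alpha^2=\eta_2$. With $\Theta=(1-\nu)/(1-\nu\xi^2)\ge1$ we have
\[
\vartheta_1^0\nu/\rho_0=1,\qquad \bar\vartheta_1\nu/\rho_0=\Theta,\qquad \bar\rho/\rho_0=\xi^2\Theta .
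\]
The numbers $\Theta$, $\rho_0$, $\bar\rho$ and $\rho_0/d$ are nondecreasing in $\nu$, and the series $F_j$ have positive coefficients. Expanding in powers of $\alpha$, we see that
\[
g,\qquad \frac{E_j}{\eta_j},\qquad \frac{D_j}{\eta_j},\qquad \frac{\bar F_j}{\eta_j},\qquad
\frac{\bar\vartheta_j\bar F_j}{\rho_0\eta_j},\qquad \frac{\bar\vartheta_j\widetilde F_j}{\rho_0\eta_j}
\]
depend only on $\alpha$ and $\nu$ and are nondecreasing in both. So (\ref{ineq}) follows from the table, and $\beta/\rho_0$ is largest at the corner.

In case A this gives $\beta<0.8\rho_0$, with $\rho_0<\frac14$. In case B it gives $\beta<0.19\rho_0$. There $\rho_0<0.413$ if $\alpha\le0.44$, and $0.628<\rho_0<0.69$ if $0.53\le\alpha\le0.55$. In each case $[\rho_0-\beta,\rho_0+\beta]$ misses $\frac12\mathbb Z$.
\end{proof}

\subsection{Existence}

Let $\|\cdot\|$ be the $\ell^1$ norm of the Fourier coefficients of a $2\pi$-periodic function of $\theta$. It is submultiplicative and dominates the supremum norm.

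\begin{proposition}\label{exist}
For $0<\alpha\le\alpha^*$ the system (\ref{sys}) has a $2\pi$-periodic solution, depending analytically on $\alpha$ and $\varsigma$, with $p_1=e^{w_1}$, $p_2=\alpha^{-1}e^{w_2}$ and
\begin{equation}\label{size}
\|Z_j\|\le\frac{\eta_j}{\eta_j^*}R_j,\qquad \|w_j\|\le\bar\vartheta_j\bar F_j,\qquad \|w_1\|+\|w_2\|<R_0 .
\end{equation}
For $\varsigma=0$ it is $Z_j=w_j=0$.
\end{proposition}

\begin{proof}
Consider the complex Banach space of triples $(Z_1,Z_2,w)$ of functions of finite norm, with $w$ even. On this space we define
\[
X_j(\theta)=\frac{Z_j(\theta)+Z_j(-\theta)}2,\qquad Y_j(\theta)=\frac{Z_j(\theta)-Z_j(-\theta)}{2\ii}.
\]
These are complex linear in $Z_j$ and have norm at most $\|Z_j\|$. They are the real and imaginary parts of $Z_j$ when its Fourier coefficients are real. The functions $X_j,s,\rho,A_j$ are even, and $Y_j,B_j$ are odd.

On the domain $\mathcal B=\{\|Z_j\|<R_j,\ \|w\|<R_0\}$ define a map $(Z_1,Z_2,w)\mapsto(\hat Z_1,\hat Z_2,w_1-w_2)$ by
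\begin{equation}\label{map}
\Big(\frac d{d\theta}-\ii\vartheta_j^0\Big)\hat Z_j=\ii(\rho-\rho_0)Z_j+\vartheta_j\Phi_j,\qquad
w_j'=\frac{2\vartheta_jB_j}{1+X_j},\qquad \int_0^{2\pi}w_j\,d\theta=0 .
\end{equation}
The operator in the first equation has an inverse of norm $1/d$. The right-hand side of the second is odd, so $w_j$ is periodic and even.

By (\ref{sN}) and the choice of $\xi$, on $\mathcal B$ we have $\|s-\alpha\|\le\alpha(\xi-1)$ and $\|\mathcal N-\nu\|\le\nu(\xi^2-1)$. Hence
\[
\|s^l-\alpha^l\|\le(\alpha\xi)^l-\alpha^l,\qquad \|\rho-\rho_0\|\le\bar\rho-\rho_0 .
\]
All series converge uniformly on $\mathcal B$, so the map is holomorphic. Let $\Phi_j^0$ be the value of $\Phi_j$ at the origin of $\mathcal B$, that is, (\ref{fourier}) with $s=\alpha$. The majorants (\ref{F}) give
\[
\|\Phi_j^0\|\le F_j(\alpha),\qquad \|\Phi_j-\Phi_j^0\|\le\bar F_j-F_j(\alpha),\qquad \Big\|\frac{2B_j}{1+X_j}\Big\|\le\bar F_j .
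\]
Therefore $\|w_j\|\le\bar\vartheta_j\bar F_j$ and $\|\vartheta_j\Phi_j-\vartheta_j^0\Phi_j^0\|\le dD_j$.

The contribution of $\vartheta_j^0\Phi_j^0$ to $\hat Z_j$ is estimated harmonic by harmonic. The divisors $|k-\vartheta_j^0|$ are at least $1$, with two exceptions for each $j$. These are $k=1,2$ for $j=1$ and $k=0,1$ for $j=2$, where the divisors are $\rho_0$ and $1-\rho_0$. By (\ref{fourier}) and (\ref{harm}) this contribution has norm at most $E_j$. Altogether,
\begin{equation}\label{self}
\|\hat Z_j\|\le E_j+D_j+g\|Z_j\| .
\end{equation}

By Lemma \ref{const}, Theorem \ref{eh} applies. The fixed point satisfies (\ref{size}) by (\ref{self}) and (\ref{ineq}). The map preserves the triples with real Fourier coefficients, so the fixed point, which is the limit of the iterates of the origin, is such a triple. It thus solves (\ref{sys}).

A small complex change of $(\alpha,\varsigma)$ changes the map by a uniformly small amount on $\mathcal B$, so Theorem \ref{eh} still applies. The iterates of the origin are then uniformly bounded holomorphic functions of the parameters and converge pointwise. Their limit is holomorphic.
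\end{proof}

Since $\mathcal N\le\nu\xi^2<1$, we have $\dot\theta>0$ along this solution. It defines a periodic orbit $\Orb_\alpha$ of the reduced spatial problem.

\subsection{Linear Stability}

Let $\alpha\in J$. Extend $\theta$ to nearby spatial configurations by projecting them to the horizontal plane, and use the section $\theta=0$. By the reflection in that plane, the linearized Poincar\'e map is the symplectic direct sum of a horizontal part of dimension $4$ and a vertical part of dimension $2$. We show that neither has the eigenvalue $\pm1$, for any $\varsigma\in[0,1]$.

\medskip
\noindent\textbf{Horizontal variations.} These are the solutions of the linearization of (\ref{sys}) with $\delta H=\delta C=0$. Put
\[
\gamma=\frac{G_1}{G_2}=\frac{\eta_2}{\eta_1}e^{w/2},\qquad \hat\nu=\nu e^{3w/2},\qquad |\delta Z|=|\delta Z_1|+|\delta Z_2| .
\]
The condition $\delta C=0$ says that $\delta\log p_2=-\gamma\,\delta\log p_1$. From (\ref{energy}), at fixed $\theta$,
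\[
\delta H=\sum_{j=1}^2\frac{\mu_jM_j}{p_j}\Big(\frac{b_j}2\,\delta\log p_j+f_j\Big),
\]
where
\[
b_j=1-|Z_j|^2-2(1+X_j)A_j,\qquad f_j=\re(\overline{Z_j}\,\delta Z_j)+A_j\,\delta X_j .
\]
The second coefficient $\mu_2M_2/p_2$ is $\hat\nu/\gamma$ times the first. Hence
\[
\delta w=(1+\gamma)\,\delta\log p_1=-2\,\frac{(1+\gamma)f_1+\hat\nu(1+\gamma^{-1})f_2}{b_1-\hat\nu b_2}.
\]
The number $\gamma$ may be arbitrarily large or small. However, (\ref{size}) and (\ref{ineq}) give $|Z_j|+|A_j|\le(\eta_j/\eta_j^*)(R_j+\bar F_j^*)$, and so
\begin{align*}
(1+\gamma)|f_1|&\le\big(1+e^{R_0/2}\eta_2^*/\eta_1^*\big)(R_1+\bar F_1^*)\,|\delta Z_1|,\\
\hat\nu(1+\gamma^{-1})|f_2|&\le\nu^*e^{3R_0/2}\big(1+e^{R_0/2}\eta_1^*/\eta_2^*\big)(R_2+\bar F_2^*)\,|\delta Z_2| .
\end{align*}
In case A both constants are below $0.043$, and $b_1-\hat\nu b_2>0.93$. In case B both are below $0.017$, and $b_1-\hat\nu b_2>0.58$. Thus $\delta Z_1,\delta Z_2$ are coordinates on the horizontal part, and $|\delta w|\le0.1|\delta Z|$.

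Since $0.1+1/(1-R_j)<1.14$, it follows from (\ref{sN}), (\ref{sys}) and the majorants that
\[
|\delta\log s|\le1.14|\delta Z|,\qquad |\delta\rho|\le1.14\cdot2\bar\rho(1+\bar\rho)|\delta Z|,\qquad
|\delta\Phi_j|\le1.14\big(\widetilde F_j+\tfrac12\bar F_j\big)|\delta Z| .
\]
In the last bound, $\widetilde F_j$ comes from the variation of $s$, and $\frac12\bar F_j$ from that of $Y_j/(1+X_j)$. The variational equation is
\[
\delta Z_j'-\ii\vartheta_j^0\delta Z_j=\ii(\rho-\rho_0)\delta Z_j+(\ii Z_j+\Phi_j)\delta\rho+\vartheta_j\delta\Phi_j ,
\]
and therefore
\begin{equation}\label{hor}
|\delta Z_j'-\ii\vartheta_j^0\delta Z_j|\le(\bar\rho-\rho_0)|\delta Z_j|+\beta_j|\delta Z| .
\end{equation}
An eigenvalue $\pm1$ would give a nonzero $4\pi$-periodic solution. By Parseval's identity, the $L^2$ norm of the left-hand side of (\ref{hor}) would be at least $\operatorname{dist}(\rho_0,\frac12\mathbb Z)\|\delta Z_j\|_{L^2}$. Summing over $j$ would give $\operatorname{dist}(\rho_0,\frac12\mathbb Z)\le\beta$, contrary to Lemma \ref{const}.

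\medskip
\noindent\textbf{Vertical variations.} Let $V_c=\partial V/\partial(\cos\theta)$. By (\ref{jac}), $\ddot x_j$ is a scalar multiple of $x_j$ plus $M_j\kappa_jV_c\,x_{3-j}/(r_1r_2)$. The vertical variations $\zeta_1,\zeta_2$ of $x_1,x_2$ satisfy the linear equations with the same scalar coefficients. Define the tilts $U_j\in\mathbb C$ by
\[
\zeta_j=\re(\overline{U_j}\,x_j),\qquad \dot\zeta_j=\re(\overline{U_j}\,\dot x_j).
\]
Differentiating, we obtain
\[
\re\big(\overline{\dot U_j}\,x_j\big)=0,\qquad
\re\big(\overline{\dot U_j}\,\dot x_j\big)=\frac{M_j\kappa_jV_c}{r_1r_2}\re\big(\overline{(U_{3-j}-U_j)}\,x_{3-j}\big).
\]
The derivative of $P_l$ is bounded by $l(l+1)/2$ on $[-1,1]$. Hence
\[
\Big|\frac{dU_j}{d\theta_j}\Big|\le\frac{\kappa_jr_j|V_c|}{1+X_j}\,|U_2-U_1|\le\widetilde F_j\,|U_2-U_1| .
\]
The angular momentum stays vertical to first order exactly when $G_1U_1+G_2U_2=0$. So the rotation invariant quantity $Z_3=\overline{(U_2-U_1)}\,e^{\ii\theta_2}$ is a coordinate on the vertical part, and
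\[
|Z_3'-\ii\rho_0Z_3|\le\big(\bar\rho-\rho_0+\bar\vartheta_1\widetilde F_1+\bar\vartheta_2\widetilde F_2\big)|Z_3|\le\beta|Z_3| .
\]
The eigenvalues $\pm1$ are excluded as before.

\medskip
\noindent\textbf{Definiteness.} For $\varsigma=0$ the linearized map $L_0$ multiplies $\delta Z_1,\delta Z_2,Z_3$ by $e^{2\pi\ii\rho_0}\neq\pm1$. On the horizontal part $\delta p_j=0$, and the symplectic form is
\[
\sum_j\mu_j\,d\dot r_j\wedge dr_j=\sum_jG_j\,dX_j\wedge dY_j .
\]
Thus $[v,L_0v]=\sin(2\pi\rho_0)\sum_jG_j|\delta Z_j|^2$, which is definite because both orbits are prograde. On the vertical part $L_0$ is a rotation of a plane, so the form is definite there too. Applying Lemma \ref{krein} to each part, we have proved the following.

\begin{theorem}\label{elliptic}
In cases A and B, the orbit $\Orb_\alpha$ of the reduced spatial three-body problem is elliptic for every $\alpha\in J$.
\end{theorem}

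\section{Quasi-periodic Motions Near the Periodic Orbits}

In this section we prove the following three theorems.

\begin{theorem}\label{main0}
Fix masses as in case A or B. For all but countably many $\alpha\in J$, the orbit $\Orb_\alpha$ is elliptic and nondegenerate. For such $\alpha$, every $SO(3)$-invariant neighbourhood of this orbit in the $12$-dimensional phase space contains an invariant set of positive Lebesgue measure consisting of quasi-periodic solutions.
\end{theorem}

\begin{theorem}\label{main1}
For every choice of positive masses $m_1,m_2,m_3$, there is a set of initial conditions of positive Lebesgue measure for which the solution of (\ref{newton}) is quasi-periodic and satisfies
\[
1<|\mathbf q_j(t)-\mathbf q_k(t)|<10\qquad\text{for all }t\in\mathbb R,\ j\neq k .
\]
\end{theorem}

\begin{theorem}\label{main2}
Let $0<m_2\le10^{-3}m_1$, $0<m_3\le3\cdot10^{-4}m_1$ and $\alpha\in(0,0.44]\cup[0.53,0.55]$. There is a set of initial conditions of positive Lebesgue measure for which the solution of (\ref{newton}) is quasi-periodic and its osculating Jacobi elements satisfy, for all $t\in\mathbb R$,
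\[
0.99\,\alpha<a_1/a_2<1.01\,\alpha,\qquad e_1<0.01,\qquad e_2<0.01,\qquad i<0.01 .
\]
\end{theorem}

In view of Theorem \ref{elliptic} and Lemma \ref{cont}, the main task is to show that $\Orb_\alpha$ is nondegenerate for small $\alpha$. No uniformity is needed here. The masses are fixed, and all constants may depend on them.

\subsection{The Hierarchical Limit}

A scaling of a solution multiplies the symplectic form by a constant and does not affect nondegeneracy. For small $\alpha$ we may therefore rescale $\Orb_\alpha$ to the energy $-h_1/2$. Put $\varepsilon=1/C$. By (\ref{size}), $Z_1=O(\alpha^{3/2})$, $Z_2=O(\alpha^2)$ and $w_j\to0$ as $\alpha\to0$. Hence $\varepsilon\asymp\alpha^{1/2}$, and in the coordinates of Section 4 we have $\Lambda\to1$ and $z\to0$ uniformly along the orbit. The angle $\ell$ increases by $2\pi$ in one period.

We now study the level $H=-h_1/2$ for small $\varepsilon$. All estimates hold on complex neighbourhoods of $\{\Lambda=1,\ \ell\in\mathbb R/2\pi\mathbb Z,\ z=0\}$ which do not depend on $\varepsilon$, and so they may be differentiated. There $r_2\asymp\varepsilon^{-2}$, $V_2=O(\varepsilon^6)$ and $V-V_2=O(\varepsilon^8)$.

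Solve $H=-h_1/2$ for $\Lambda=-K(z,\ell)$. With $\ell$ as time, the motion on the level has the Hamiltonian $K$, and the Poincar\'e map is its time-$2\pi$ map. Let $b=h_2/h_1$. If $V$ is omitted from (\ref{Hred}), the equation reads
\[
\Lambda^{-2}=1-b\varepsilon^2\big(1+\varepsilon(S-\Lambda)\big)^{-2}.
\]
Its solution $\Lambda=-K_0(S)=1+O(\varepsilon^2)$ satisfies
\begin{equation}\label{K0}
\frac{dK_0}{dS}=b\varepsilon^3(1+O(\varepsilon)),\qquad \frac{d^2K_0}{dS^2}=-3b\varepsilon^4(1+O(\varepsilon)).
\end{equation}
Restoring $V$, we get
\[
K=K_0(S)-\frac{\mu_1m_3}{h_1}V_2\big|_{\Lambda=1}+O(\varepsilon^8).
\]
In particular the Poincar\'e map is $z\mapsto z+2\pi\ii b\varepsilon^3z+O(\varepsilon^4)$. It has exactly one fixed point in a ball of fixed radius about $0$, and for small $\alpha$ this point corresponds to $\Orb_\alpha$.

Next we average twice, as in \cite{JM,F02,Zhao}. Fix a large integer $n$. A term of size $\varepsilon^m$, $m\ge6$, with zero mean in $\ell$ is removed by a generating function of size $\varepsilon^m$. Since $K$ is constant up to $O(\varepsilon^3)$, the new terms have size $\varepsilon^{m+3}$. After finitely many steps the dependence on $\ell$ is $O(\varepsilon^n)$.

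Then we average over the circle action $z\mapsto e^{\ii t}z$ generated by $S$. By (\ref{K0}), a term of size $\varepsilon^m$ with zero mean is removed by a generating function of size $\varepsilon^{m-3}$, independent of $\ell$. Since $K-K_0=O(\varepsilon^6)$, the new terms again have size $\varepsilon^{m+3}$. After finitely many steps the Hamiltonian is
\begin{equation}\label{avg}
K_0(S)+\bar K(z)+O(\varepsilon^n),
\end{equation}
where $\bar K$ is independent of $\ell$ and invariant under the circle action.

The two averages together are the average over $\ell_1$ and $\ell_2$. So by (\ref{quad}) there is a constant $c>0$ such that
\[
\bar K=-c\,\varepsilon^6W,\qquad
W=\frac{Q}{(\varepsilon\Lambda_2)^3(\varepsilon G_2)^3}+O(\varepsilon^2)=\big(1+\varepsilon(6-6S+3I_2)\big)Q+O(\varepsilon^2).
\]
Here $\Lambda=1$, so that $G_1=1-I_1$ and $e_1^2=2I_1-I_1^2$. By its invariance, $W$ has no terms of odd degree in $z$. Using (\ref{incl}), we find that its terms of degree $2$ and $4$ are
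\begin{align}
W_2&=12(1+6\varepsilon)\big(I_1+\varepsilon I_2-(1+\varepsilon)I_3\big)-24\varepsilon S+O(\varepsilon^2),\label{W2}\\
W_4&=-6I_1^2-48I_1I_3+6I_3^2+60I_1I_3\cos2(\varphi_1-\varphi_3)+O(\varepsilon).\label{W4}
\end{align}

\subsection{Nonresonance of the Frequencies}

Consider first the truncated Hamiltonian $K_0+\bar K$, which has an equilibrium at $z=0$. By its invariance, $W_2$ is a Hermitian form. By (\ref{W2}), it is $O(\varepsilon^2)$-close to a diagonal form with entries near $12,0,-12$. It is therefore diagonalized by a unitary map $\mathrm{Id}+O(\varepsilon^2)$. This map is symplectic, preserves $S$, and leaves (\ref{W4}) valid. The frequencies are
\[
\omega=\omega_0\,(1,1,1)-12c\,\varepsilon^6(1+6\varepsilon)\,(1,\ \varepsilon,\ -1-\varepsilon)+O(\varepsilon^8),\qquad \omega_0=b\varepsilon^3(1+O(\varepsilon)).
\]
For $k\in\mathbb Z^3$ with $0<|k|\le4$ there are three possibilities.
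\begin{description}
\item[1)] If $k_1+k_2+k_3\ne0$, then $|k\cdot\omega|\asymp\varepsilon^3$.
\item[2)] If $k_1+k_2+k_3=0$ and $k_1\ne k_3$, then $|k\cdot\omega|\asymp\varepsilon^6$.
\item[3)] Otherwise $k=\pm(1,-2,1)$, and $|k\cdot\omega|=36c\,\varepsilon^7(1+O(\varepsilon))$.
\end{description}
So for small $\varepsilon$ the multipliers $\lambda_j=e^{2\pi\ii\omega_j}$ satisfy
\begin{equation}\label{div}
|\lambda^k-1|\ge c\,\varepsilon^7,\qquad 0<|k|\le4 .
\end{equation}

\subsection{Nondegeneracy of the Normal Form}

There are no cubic terms, so the quartic part of the Birkhoff normal form of $K_0+\bar K$ is the average of its quartic part over $\varphi_1,\varphi_2,\varphi_3$. By (\ref{K0}) and (\ref{W4}), its Hessian in the actions is
\[
\mathcal T=-3b\varepsilon^4(1+O(\varepsilon))\,\mathbf 1\mathbf 1^\top-c\,\varepsilon^6\big(T+O(\varepsilon)\big),\qquad
T=\begin{pmatrix}-12&0&-48\\0&0&0\\-48&0&12\end{pmatrix},
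\]
where $\mathbf 1=(1,1,1)^\top$ and the first $O(\varepsilon)$ is a scalar. We use the identity
\[
\det(M+x\mathbf 1\mathbf 1^\top)=\det M+x\,\mathbf 1^\top(\operatorname{adj}M)\mathbf 1 .
\]
Since $\mathbf 1^\top(\operatorname{adj}T)\mathbf 1=-12^2-48^2=-2448$, it gives
\begin{equation}\label{det}
\det\mathcal T=7344\,b\,c^2\varepsilon^{16}\,(1+O(\varepsilon)).
\end{equation}
The matrix $\tau$ of the time-$2\pi$ map is a nonzero constant multiple of $\mathcal T$.

It remains to restore the remainder in (\ref{avg}), which changes the time-$2\pi$ map by $O(\varepsilon^n)$. The fixed point, and the $3$-jet of the map at that point, change by $O(\varepsilon^{n-3})$. The unperturbed linear part is unitary, and by (\ref{div}) the gaps between its eigenvalues and all divisors of the normalization are at least $c\,\varepsilon^7$. Computing $\tau$ from the $3$-jet takes a fixed number of divisions by these quantities. Hence the multipliers and $\det\tau$ change by $O(\varepsilon^{n-n_0})$, with $n_0$ independent of $n$. For large $n$ this is negligible in (\ref{div}) and (\ref{det}). We have proved the following.

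\begin{proposition}\label{small}
For fixed masses, $\Orb_\alpha$ is nondegenerate for all sufficiently small $\alpha>0$.
\end{proposition}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{main0}]
By Proposition \ref{exist}, the Poincar\'e maps of $\Orb_\alpha$ depend analytically on $\alpha$ on the whole interval $(0,\alpha^*)$. By Proposition \ref{small} and Lemma \ref{cont}, $\Orb_\alpha$ is nondegenerate for all but countably many $\alpha$. By Theorem \ref{elliptic}, it is elliptic for $\alpha\in J$.

Fix $\alpha$ with both properties. No multiplier equals $1$, so the orbit continues to all nearby values of $H$ and $C$. The continued orbits are elliptic, because the multipliers are simple, and they are nondegenerate. By Theorem \ref{kam}, on each of these reduced levels the invariant tori inside the given neighbourhood fill a set of positive measure.

On a torus of the Poincar\'e map, the return time and the angle of rotation about the angular momentum during one return are analytic functions. The translation is Diophantine, so they are cohomologous to constants. The corresponding solutions of (\ref{newton}) are therefore quasi-periodic.

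The energy and the angular momentum vector form a submersion near the orbit, since $SO(3)$ acts freely there and $\Orb_\alpha$ is not an equilibrium. The union of the tori over all nearby levels is measurable: by Montel's theorem it is exhausted by countably many compact families, obtained by bounding the Diophantine constants and the data of the analytic embeddings. By Fubini's theorem it has positive measure in the full phase space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Number the bodies so that $m_3$ is the smallest mass; we are then in case A. Choose $\alpha\in(0.119,0.12)$ outside the exceptional set of Theorem \ref{main0}. Along $\Orb_\alpha$ we have $r_1/r_2\le\alpha\xi<\frac12$, so every mutual distance lies between $r_1$ and $r_1+r_2$. Since $r_j=p_j/(1+X_j)$, (\ref{size}) gives
\[
\frac{\sup(r_1+r_2)}{\inf r_1}\le e^{2R_0}\frac{1+R_1}{1-R_1}+\frac{e^{R_0}}{\alpha}\,\frac{1+R_1}{1-R_2}<1.077+\frac{1.049}{0.119}<9.9 .
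\]
After a scaling, all mutual distances along the orbit lie in a compact subset of $(1,10)$. Apply Theorem \ref{main0} to the neighbourhood in which they lie in $(1,10)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The masses are as in case B. Choose $\alpha'\in J$ outside the exceptional set, with $|\alpha'/\alpha-1|<10^{-3}$. Along $\Orb_{\alpha'}$ we have $i=0$, $e_1\le0.004$ and $e_2\le0.008$. Moreover
\[
\frac{a_1}{a_2}=\alpha'e^w\,\frac{1-e_2^2}{1-e_1^2},\qquad |w|<0.006 .
\]
So the stated inequalities define a neighbourhood of this orbit, and Theorem \ref{main0} applies.
\end{proof}

\begin{remark}
The three theorems also hold for the planar problem, with Lebesgue measure on its own phase space. One omits the vertical variations and replaces $\mathcal T$ by its upper left $2\times2$ block, whose determinant is $-36\,bc\,\varepsilon^{10}(1+O(\varepsilon))$.
\end{remark}

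\end{document}
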